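\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bk}{\Bbbk}
\newcommand{\gR}{\mathbf{R}}
\newcommand{\gN}{\mathbf{N}}
\newcommand{\lra}{\longrightarrow}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{MainCor}[MainThm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Nilpotence and general linear groups of infinite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the general linear groups of an infinite field have homological stability of slope greater than $1$ if and only if its Milnor $K$-theory, with the same coefficients, vanishes in high degrees. This applies with finite coefficients to fields of finite cohomological dimension, and integrally to totally imaginary number fields. For all number fields, and for the real numbers, we obtain secondary homological stability. The proofs use a nilpotence theorem for $E_\infty$-algebras which requires no finiteness hypothesis.
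\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a field and $\bk$ a commutative ring. The failure of the stabilisation map $\GL_{n-1}(F)\to \GL_n(F)$ to be a homology isomorphism is measured by the groups
\[H_d(\GL_n(F),\GL_{n-1}(F);\bk).\]
We say there is \emph{stability of slope $\lambda$} if they vanish for $d<\lambda n-c$, for some constant $c$. For finite fields other than $\bF_2$, Quillen proved stability of slope $1$ (see \cite{SW}). Galatius, Kupers, and Randal-Williams \cite{finite} improved his range in the defining characteristic, by treating all the groups $\GL_n(\bF_q)$ together as an $E_\infty$-algebra.

For infinite fields the standard range is due to Suslin \cite{Suslin} and Nesterenko--Suslin \cite{NS}, who also identified the first obstruction to improving it:
\begin{equation}\label{eq:NS}
H_d(\GL_n(F),\GL_{n-1}(F);\bk)\cong
\begin{cases}0&\text{if $d<n$,}\\ K_n^M(F)\otimes\bk&\text{if $d=n$.}\end{cases}
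\end{equation}
Here $K^M_*$ is Milnor $K$-theory. Thus slope $1$ is optimal if $K_n^M(F)\otimes \bk$ never vanishes. For many fields of arithmetic or geometric interest it does vanish for large $n$, and \eqref{eq:NS} leaves open whether the slope can then be improved. Two cases were treated in \cite[Theorem E]{infinite}: the slope is at least $3/2$ with $\bF_\ell$-coefficients if $F^\times$ is $\ell$-divisible, and at least $4/3$ with $\bQ$-coefficients if $K_2(F)$ is torsion.

\subsection{Homological stability}
Our main result is that Milnor $K$-theory is the only obstruction to passing slope $1$.

\begin{MainThm}\label{thm:A}
Let $F$ be an infinite field, $\bk$ a commutative ring, and $m\geq1$. If $K_m^M(F)\otimes\bk=0$, then
\[H_d(\GL_n(F),\GL_{n-1}(F);\bk)=0\qquad\text{for } d\leq n+\frac{n-m}{m+1}.\]
In particular, there is stability of some slope greater than $1$ if and only if $K_m^M(F)\otimes\bk=0$ for some $m$.
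\end{MainThm}

For $m=1$ and $m=2$ this gives the two ranges quoted above, with arbitrary coefficients. Known results on Milnor $K$-theory supply the hypothesis in many further cases.

\begin{MainCor}\label{cor:B}
Let $F$ be an infinite field.
\begin{enumerate}[(i)]
\item If $\ell\neq\operatorname{char}F$ is a prime and $\operatorname{cd}_\ell(F)=c<\infty$, there is stability of slope $\frac{c+3}{c+2}$ with $\bF_\ell$-coefficients.
\item If $\operatorname{char}F=p$ and $[F:F^p]=p^r<\infty$, there is stability of slope $\frac{r+3}{r+2}$ with $\bF_p$-coefficients.
\item If $F$ is a global field without real places, then
\[H_d(\GL_n(F),\GL_{n-1}(F);\bZ)=0\qquad\text{for } d\leq \tfrac{5n-3}{4}.\]
For any global field the same holds with $\bZ[1/2]$-coefficients.
\item If $F$ is the function field of a curve over a global field $k$, there is stability of slope greater than $1$ with $\bZ[1/2]$-coefficients, and with $\bZ$-coefficients if $k$ has no real places.
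\end{enumerate}
\end{MainCor}

Parts (i) and (ii) cover every infinite finitely generated field at every odd prime, and also at the prime $2$ if the field cannot be ordered.

\subsection{Secondary homological stability}
If $F$ can be ordered, the symbols $\{-1,\ldots,-1\}$ are all non-zero, so slope $1$ is optimal integrally. In this case the relative groups themselves can stabilise. Let $\rho\in H_1(\GL_1(F);\bk)$ be the class of $-1$.

\begin{MainThm}\label{thm:C}
Let $F$ be an infinite field such that $\{-1\}\cdot-\colon K_{m-1}^M(F)\otimes\bk\to K_m^M(F)\otimes\bk$ is surjective, for some $m\geq 1$. Then
\[\rho\cdot-\colon H_{d-1}(\GL_{n-1}(F),\GL_{n-2}(F);\bk)\lra H_d(\GL_n(F),\GL_{n-1}(F);\bk)\]
is surjective for $d\leq n+\frac{n-2m}{2m+1}$, and bijective for $d\leq n-1+\frac{n-2m}{2m+1}$.
\end{MainThm}

This applies to every number field with $\bk=\bZ$ and $m=3$, and to $\bR$ with $\bk=\bF_2$ and $m=1$. More generally it applies with $\bk=\bF_2$ whenever $\operatorname{char}F\neq2$ and $\operatorname{cd}_2(F(\sqrt{-1}))<m$.

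\subsection{Perfect fields}
Quillen's vanishing theorem \cite{Quillen} implies that $\GL_n(\overline{\bF}_p)$ is $\bF_p$-acyclic. One may ask the same for every infinite perfect field of characteristic $p$; this is the analogue in the defining characteristic of the Friedlander--Milnor conjecture. We reduce it to a question about the affine line. Write $A_{\mathrm{perf}}$ for the perfect closure of an $\bF_p$-algebra $A$.

\begin{MainThm}\label{thm:D}
Fix a prime $p$ and integers $n,D\geq1$. The following are equivalent, with $F$ ranging in each statement over all infinite perfect fields of characteristic $p$.
\begin{enumerate}[(i)]
\item $H_d(\GL_n(F);\bF_p)=0$ for $0<d\leq D$.
\item For each non-empty open $V\subset\mathbb{A}^1_F$ and each $d\leq D$, the map
\[H_d(\GL_n(\mathcal{O}(V)_{\mathrm{perf}});\bF_p)\lra H_d(\GL_n(F);\bF_p)\]
given by evaluation at $x\in V(F)$ is independent of $x$.
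\end{enumerate}
\end{MainThm}

Morel \cite{Morel} has related the Friedlander--Milnor conjecture away from the characteristic to homotopy invariance, using $\mathbb{A}^1$-homotopy theory. Our argument is elementary.

These results fall short of a complete answer in two ways. We do not determine the optimal slope in Theorem \ref{thm:A} (see Section \ref{sec:sharp}), and Theorem \ref{thm:D} is only a reduction: we do not prove either of its two statements.

\section{Recollections on the $E_\infty$-algebra of general linear groups}

\subsection{Graded algebras and modules}
We work in the stable $\infty$-category of $\bN$-graded chain complexes over $\bk$, with the Day convolution tensor product. The additional grading is called \emph{rank}, and $H_{n,d}(X)=H_d(X(n))$. We write $\Sigma^{n,d}$ for the shift by bidegree $(n,d)$. For a function $f$ of the rank, $X$ is \emph{$f(n)$-connective} if $H_{n,d}(X)=0$ for $d<f(n)$.

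Let $\gR$ be a unital $E_\infty$-algebra with $\gR(0)\simeq\bk$. For an $\gR$-module $X$ put $Q(X)=\bk\otimes_\gR X$. This functor is symmetric monoidal, and it records the cells of $X$ in the following sense.

\begin{lemma}\label{lem:cells}
Let $M$ and $X$ be $\gR$-modules. If $M$ is $(\lambda n+a)$-connective and $Q(X)$ is $(\lambda n+b)$-connective, then $M\otimes_\gR X$ is $(\lambda n+a+b)$-connective.
\end{lemma}

\begin{proof}
Put $X_0=X$. Given $X_j$ vanishing in ranks $<j$, let $X_{j+1}$ be the cofibre of $\gR\otimes X_j(j)\to X_j$, where $X_j(j)$ is placed in rank $j$. Then $X_{j+1}$ vanishes in ranks $\leq j$, and $Q(X_j)\to Q(X_{j+1})$ is an equivalence in ranks $>j$. It follows that $X_j(j)\simeq Q(X)(j)$. Hence $M\otimes_\gR X$ has a filtration, finite in each rank, with quotients $M\otimes Q(X)(j)$. These have the stated connectivity.
\end{proof}

\subsection{General linear groups}
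Let $F$ be an infinite field. Block sum of matrices gives an $E_\infty$-algebra $\gR_\bk$ with
\[\gR_\bk(n)=C_*(B\GL_n(F);\bk),\qquad n\geq0,\]
the unitalisation of the one in \cite[Section 3]{finite}. Let $\sigma\in H_{1,0}(\gR_\bk)$ be the class of a point. The cofibre $\gR_\bk/\sigma$ of multiplication by $\sigma$ satisfies
\[H_{n,d}(\gR_\bk/\sigma)=H_d(\GL_n(F),\GL_{n-1}(F);\bk).\]
Under \eqref{eq:NS}, the product of $a_1,\ldots,a_n\in F^\times\otimes\bk=H_{1,1}(\gR_\bk)$ corresponds to the symbol $\{a_1,\ldots,a_n\}$. Passing to $H_0$ gives a map of $E_\infty$-algebras
\[\gR_\bk\lra\gN_\bk=\bk[\sigma].\]

For an augmented $E_\infty$-algebra $A$ over $\bZ$, let $BA=\bZ\otimes_A\bZ$. Besides \eqref{eq:NS}, we use the following theorem of Galatius, Kupers, and Randal-Williams; see \cite[Section 1.2]{infinite}, where it is phrased in terms of $E_2$-homology.

\begin{theorem}\label{thm:GKRW}
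For $n\geq1$ there are isomorphisms
\[H_{n,d}(B^2\gR_\bZ)\cong H_{d-2n}(\GL_n(F);\St(F^n)\otimes\St(F^n)),\]
where $\St$ is the Steinberg module. In particular $B^2\gR_\bZ$ is $2n$-connective. The ring $\bigoplus_nH_{n,2n}(B^2\gR_\bZ)$ is a divided power algebra $\Gamma_\bZ[x]$ on a class of rank $1$.
\end{theorem}

We need it in the following form.

\begin{proposition}\label{prop:I}
If $I$ is the fibre of $\gR_\bk\to\gN_\bk$, then $Q(I)$ is $(2n-1)$-connective.
\end{proposition}

\begin{proof}
By base change we may take $\bk=\bZ$. As $Q(I)$ is the fibre of $\bZ\to C=\bZ\otimes_{\gR_\bZ}\gN_\bZ$, it suffices to prove that $C$ is $2n$-connective.

The homology of $B^2\gN_\bZ$ is that of $K(\bZ,2)$, a divided power algebra on a class of bidegree $(1,2)$. On the line $d=2n$, the map $B^2\gR_\bZ\to B^2\gN_\bZ$ induces a ring map $\Gamma_\bZ[x]\to\Gamma_\bZ[x]$. It is an isomorphism in rank $1$, and hence in all ranks, as the rings are torsion-free. The cofibre of $B^2\gR_\bZ\to B^2\gN_\bZ$ is therefore $(2n+2)$-connective. The functor $B$ preserves pushouts of $E_\infty$-algebras, so
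\[B^2C\simeq\bZ\otimes_{B^2\gR_\bZ}B^2\gN_\bZ.\]
Thus the augmentation ideal of $B^2C$ is $(2n+2)$-connective.

Now let $A(0)\simeq\bZ$ and $c\geq0$, and suppose the augmentation ideal of $BA$ is $(2n+c+1)$-connective. We claim that the augmentation ideal $\bar A$ of $A$ is $(2n+c)$-connective. Assume this in ranks $<n$. The bar filtration on $BA(n)$ has quotients $(\Sigma^{0,1}\bar A)^{\otimes s}(n)$, and those with $s\geq2$ have homology in degrees $\geq2n+2c+2$. So $H_{n,d}(A)\cong H_{n,d+1}(BA)=0$ for $d<2n+c$, proving the claim. Apply it to $A=BC$ with $c=1$, and then to $A=C$ with $c=0$.
\end{proof}

\section{A nilpotence theorem}

In this section we show that nilpotence on the line $d=n$ produces a vanishing line of larger slope. Randal-Williams \cite{RW} has developed a general theory of nilpotence and periodicity in homological stability. In our applications the classes on the line, and the cells above it, are infinite in number, so we treat them all at once.

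The argument combines an Adams tower with the observation that a composite of many maps, each null on bottom cells, is null in many degrees. This observation is the ``ghost lemma'' of Kelly \cite{Kelly} and Christensen \cite{Christensen}. Reading vanishing lines from composites in an Adams tower goes back to Hopkins--Palmieri--Smith \cite{HPS}.

\begin{theorem}\label{thm:nil}
Let $\gR\to\gN$ be a map of $E_\infty$-algebras with $\gR(0)\simeq\bk\simeq\gN(0)$. Let $I$ be its fibre, and suppose that $Q(I)$ is $(2n-1)$-connective. Let $m\geq1$, and let $M$ be an $\gR$-module such that
\begin{enumerate}[(i)]
\item $M$ is $n$-connective,
\item $M\otimes_\gR\gN$ is $2n$-connective,
\item for all $u_1,\ldots,u_m\in H_{1,1}(\gR)$, multiplication by $u_1\cdots u_m$ is null-homotopic as a map of $\gR$-modules $\Sigma^{m,m}M\to M$.
\end{enumerate}
Then $H_{n,d}(M)=0$ for $d\leq n+\frac{n-m}{m+1}$.
\end{theorem}

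Write $I^s$ for the $s$-fold tensor power of $I$ over $\gR$. The map $I\to\gR$ gives a tower
\[\cdots\lra M\otimes_\gR I^2\lra M\otimes_\gR I\lra M.\]
We compare two estimates for it.

\begin{lemma}\label{lem:onto}
The map $H_{n,d}(M\otimes_\gR I^s)\to H_{n,d}(M)$ is surjective for $s\leq2n-d$.
\end{lemma}

\begin{proof}
The cofibre of $M\otimes_\gR I^{j+1}\to M\otimes_\gR I^j$ is $(M\otimes_\gR\gN)\otimes_\gR I^j$. As $Q(I^j)\simeq Q(I)^{\otimes j}$ is $(2n-j)$-connective, so is this cofibre, by (ii) and Lemma \ref{lem:cells}. For $j<s\leq2n-d$ it therefore has no homology in bidegree $(n,d)$.
\end{proof}

\begin{lemma}\label{lem:zero}
The map $H_{n,d}(M\otimes_\gR I^{mk})\to H_{n,d}(M)$ is zero for $d<n+k$.
\end{lemma}

\begin{proof}
Put $J=I^m$. We have $I(0)\simeq0$, and $I(1)\simeq Q(I)(1)$ has homology in degrees $\geq1$. So $J$ vanishes in ranks $<m$, and $Q(J)(m)\simeq J(m)\simeq I(1)^{\otimes m}$ has lowest homology group
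\[H_{m,m}(J)=H_{1,1}(I)^{\otimes m}.\]
Let $P$ be the free $\gR$-module with one generator of bidegree $(m,m)$ for each $m$-tuple of elements of $H_{1,1}(I)$. Sending it to the corresponding tensor defines a cofibre sequence
\[P\lra J\overset{q}{\lra}J'.\]
Then $Q(J')$ is $(n+1)$-connective. In rank $m$ this holds because $P\to J$ is onto on $H_{m,m}$. In ranks $n>m$ it holds because $Q(J')(n)\simeq Q(J)(n)$ has homology in degrees $\geq2n-m\geq n+1$.

The composite $P\to J\to\gR$ sends each generator to a product of $m$ elements of $H_{1,1}(\gR)$. By (iii), $M\otimes_\gR P\to M$ is null on each summand, so is null. Hence the map $\phi\colon M\otimes_\gR J\to M$ factors as
\[M\otimes_\gR J\xrightarrow{1\otimes q}M\otimes_\gR J'\overset{\psi}{\lra}M\]
for a map $\psi$ of $\gR$-modules.

We claim that $\phi_k\colon M\otimes_\gR J^k\to M$ factors through $1\otimes q^{\otimes k}$. Suppose that $\phi_{k-1}\simeq\psi_{k-1}\circ(1\otimes q^{\otimes(k-1)})$. Then
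\[\phi_k\simeq\phi_{k-1}\circ(\phi\otimes1_{J^{k-1}})\simeq\psi_{k-1}\circ(\psi\otimes1_{(J')^{k-1}})\circ(1\otimes q^{\otimes k}),\]
which proves the claim by induction. Finally, $Q((J')^k)$ is $(n+k)$-connective, so $M\otimes_\gR(J')^k$ is too, by (i) and Lemma \ref{lem:cells}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nil}]
By (i) we may assume $d\geq n$. Put $k=d-n+1$. The inequality $d\leq n+\frac{n-m}{m+1}$ is equivalent to $mk\leq2n-d$. So the map $H_{n,d}(M\otimes_\gR I^{mk})\to H_{n,d}(M)$ is surjective by Lemma \ref{lem:onto}, and zero by Lemma \ref{lem:zero}.
\end{proof}

\section{General linear groups of infinite fields}

Throughout this section $\gR=\gR_\bk$ and $\gN=\gN_\bk$. By Proposition \ref{prop:I}, Theorem \ref{thm:nil} applies to the map $\gR\to\gN$. Hypothesis (iii) will come from the following lemma.

\begin{lemma}\label{lem:null}
Multiplication by $\sigma$ is null-homotopic on the $\gR$-module $\gR/\sigma$. For any homogeneous $x\in H_{*,*}(\gR)$, multiplication by $x^2$ is null-homotopic on the $\gR$-module $\gR/x$.
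\end{lemma}

\begin{proof}
We suppress shifts. Multiplication by $x$ on $\gR/x$ is null on the bottom cell, so it factors as $\alpha\circ\delta$, where $\delta\colon\gR/x\to\gR$ is the projection to the top cell. Module maps commute with multiplication by $x$ up to sign, and $x\circ\delta$ is a composite of consecutive maps in a cofibre sequence. Hence $x\circ\alpha\circ\delta\simeq\pm\,\alpha\circ x\circ\delta\simeq0$.

If $x=\sigma$, then $\alpha$ is classified by an element of $H_{2,1}(\gR/\sigma)$, which is zero by \eqref{eq:NS}.
\end{proof}

\subsection{The proof of Theorem \ref{thm:A}}
Take $M=\gR/\sigma$. It is $n$-connective by \eqref{eq:NS}, and $M\otimes_\gR\gN\simeq\bk$ is $2n$-connective. By assumption $H_{m,m}(M)=K_m^M(F)\otimes\bk=0$, so every element of $H_{m,m}(\gR)$ is a multiple of $\sigma$. By Lemma \ref{lem:null} it acts on $M$ by a null-homotopic map. Theorem \ref{thm:nil} gives the stated range. Conversely, stability of slope greater than $1$ forces $K_n^M(F)\otimes\bk=0$ for large $n$, by \eqref{eq:NS}.\qed

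\subsection{The proof of Corollary \ref{cor:B}}
For (i), the norm residue theorem \cite{Voevodsky} gives $K_m^M(F)/\ell\cong H^m(F;\mu_\ell^{\otimes m})$, which vanishes for $m=c+1$.

For (ii), the Bloch--Kato--Gabber theorem \cite[Theorem 2.1]{BK} embeds $K_m^M(F)/p$ in $\Omega^m_F$. As $\Omega^1_F$ has dimension $r$ over $F$, we may take $m=r+1$.

For (iii), Bass and Tate \cite{BT} proved that $K_m^M(F)\cong(\bZ/2)^{r_1}$ for $m\geq3$, where $r_1$ is the number of real places and the isomorphism is given by signs. So we may take $m=3$.

For (iv), let $\bk$ be the stated coefficient ring. Milnor's exact sequence \cite[Theorem 2.3]{Milnor}
\[0\lra K_4^M(k)\lra K_4^M(k(t))\lra\bigoplus_xK_3^M(k(x))\lra0,\]
where $x$ runs over the closed points of $\mathbb{A}^1_k$, shows that $K_4^M(k(t))\otimes\bk=0$. Write $F$ as a finite extension of $k(t)$, and put $b=\lfloor\log_2[F:k(t)]\rfloor$. Becher \cite{Becher} proved that $K_j^M(F)=K^M_{j-b}(k(t))\cdot K_b^M(F)$ for $j\geq b$. So we may take $m=b+4$.\qed

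\subsection{The proof of Theorem \ref{thm:C}}
Take $M=\gR/\sigma\otimes_\gR\gR/\rho$, the cofibre of
\[\rho\cdot-\colon\Sigma^{1,1}\gR/\sigma\lra\gR/\sigma.\]
It is $n$-connective. The homology of $M\otimes_\gR\gN$ lies in bidegrees $(0,0)$ and $(1,2)$, so this module is $2n$-connective. By assumption and \eqref{eq:NS}, each product of $m$ elements of $H_{1,1}(\gR)$ lies in the ideal $(\sigma,\rho)$ of $H_{*,*}(\gR)$. Each product of $2m$ such elements therefore lies in $(\sigma,\rho^2)$, and acts on $M$ by a null-homotopic map by Lemma \ref{lem:null}. Theorem \ref{thm:nil} gives $H_{n,d}(M)=0$ for $d\leq n+\frac{n-2m}{2m+1}$, and the long exact sequence of the cofibre finishes the proof.\qed

\medskip

We check the examples following the theorem. For a number field, $K_3^M(F)\cong(\bZ/2)^{r_1}$ is generated by the symbols $\{-1,-1,a\}$, since $a$ can have arbitrary signs. If $\operatorname{cd}_2(F(\sqrt{-1}))<m$, then either $\sqrt{-1}\in F$ and $K_m^M(F)/2=0$, or the hypothesis follows from the norm residue theorem and the exact sequence
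\[H^{m-1}(F;\bF_2)\xrightarrow{(-1)\cup-}H^m(F;\bF_2)\lra H^m(F(\sqrt{-1});\bF_2).\]

\subsection{Sharpness}\label{sec:sharp}
With $\bF_\ell$-coefficients, $\ell\neq\operatorname{char}F$, the slope is never greater than $2$. Let $t=[F(\mu_\ell):F]$. Then $\bZ/\ell\subset\GL_t(F)$ acts with no eigenvalue $1$. For $n=tj$, the top \'etale Chern class in $H^{2n}(\GL_n(F);\bF_\ell)$ restricts on $(\bZ/\ell)^j$ to a product of first Chern classes of non-trivial characters, so it is non-zero. It vanishes on $\GL_{n-1}(F)$, and hence
\[H_{2n}(\GL_n(F),\GL_{n-1}(F);\bF_\ell)\neq0.\]
Thus in Corollary \ref{cor:B} (i) the optimal slope lies between $\frac{c+3}{c+2}$ and $2$. The lower bound is not always attained: for algebraically closed fields, \cite[Theorem E]{infinite} gives at least $5/3$.

\section{Perfect fields in the defining characteristic}

We prove Theorem \ref{thm:D}. Write $G=\GL_n$, and take all homology with $\bF_p$-coefficients. Clearly (i) implies (ii).

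Assume (ii), and let $0<d\leq D$. By induction, we may suppose that $H_j(G(E))=0$ for $0<j<d$ and every infinite perfect field $E$ of characteristic $p$. Fix such a field $F$, put $\Gamma=G(F)$, and let $K$ be the perfect closure of the function field of the variety $G_F$. The group $\Gamma$ acts on $K$ by $(\gamma f)(x)=f(x\gamma)$, and hence on $G(K)$. Let $i\colon\Gamma\to G(K)$ be the inclusion of the constant matrices. The following two lemmas show that $H_d(\Gamma)=0$, which completes the induction.

\begin{lemma}
The map $i_*\colon H_d(\Gamma)\to H_d(G(K))_\Gamma$ is injective.
\end{lemma}

\begin{proof}
Each $w\in H_d(G(K))$ comes from $H_d(G(\mathcal{O}(W)_{\mathrm{perf}}))$ for some non-empty affine open $W\subset G_F$. As $F$ is infinite, there is a point $x\in W(F)$. Let $r(w)\in H_d(\Gamma)$ be the evaluation at $x$. Since $W$ is open in an affine space, any two of its $F$-points lie on an open subset of a line contained in $W$. By (ii), $r(w)$ is therefore independent of $x$. It is unchanged by shrinking $W$, so it depends only on $w$. Acting on $w$ by $\gamma$ replaces $x$ by $x\gamma$, so $r$ is $\Gamma$-invariant. Finally, $r\circ i_*$ is the identity.
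\end{proof}

\begin{lemma}
The map $i_*\colon H_d(\Gamma)\to H_d(G(K))_\Gamma$ is zero.
\end{lemma}

\begin{proof}
Consider the Serre spectral sequence of $\Delta=G(K)\rtimes\Gamma$. Its rows $0<j<d$ vanish by induction, and no differentials leave the bottom row because the extension splits. So $H_d(G(K))_\Gamma\to H_d(\Delta)$ is injective.

As $\Gamma$ fixes the constant matrices, $\Delta$ contains $i(\Gamma)\times\Gamma$. The tautological matrix $g\in G(K)$ satisfies $\gamma(g)=g\cdot i(\gamma)$, so in $\Delta$ we have
\[(g,1)^{-1}(1,\gamma)(g,1)=(i(\gamma),\gamma).\]
Thus the diagonal and the inclusion of the second factor induce the same map $H_d(\Gamma)\to H_d(\Delta)$. Since $H_j(\Gamma)=0$ for $0<j<d$, the diagonal sends $z\in H_d(\Gamma)$ to $i_*z\otimes1+1\otimes z$. Hence $i_*z$ vanishes in $H_d(\Delta)$, and so also in $H_d(G(K))_\Gamma$.
\end{proof}

\end{document}
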